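\documentclass[a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage[mathcal]{euscript}
\usepackage{hyperref}

\newcommand{\bydef}{:=}
\newcommand{\trace}{\mathrm{tr}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\subo}{_{\bar 0}}
\newcommand{\subuno}{_{\bar 1}}
\newcommand{\Cl}{\mathsf{C}_\ell}
\newcommand{\Repl}{\mathsf{Rep\,C}_\ell}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\val}[1]{\lVert #1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{recipe}[theorem]{Recipe}
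\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[From triangular derivations to Higman's conjecture]%
{From triangular derivations to counterexamples to Higman's conjecture via tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Higman's conjecture asserts that a Lie ring, or a finite group, with a fixed-point-free
automorphism of odd prime order $p$ has nilpotency class at most $(p^2-1)/4$. It is known to
hold for $p\leq 7$. It is shown here to fail for every prime $p\geq 11$.

No polynomial bound can replace it, as the class may exceed $4^{\sqrt p}$ for all large $p$.

The proof uses Lie algebras of triangular derivations in an auxiliary characteristic $\ell$.
These may have fixed points, but the fixed points disappear under the semisimplification of
$\Repl$.

The same construction gives groups of derived length $\lfloor\sqrt{2n}\rfloor$ with a
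fixed-point-free automorphism of order $n$, for any $n\geq 3$.
\end{abstract}

\maketitle

\section{Introduction}\label{se:Intro}

In \cite{Hig57}, Graham Higman proved that a Lie ring with a fixed-point-free automorphism of
prime order $p$ is nilpotent, of class bounded in terms of $p$ alone. The best bound $h(p)$ is
called \emph{Higman's function}. It also bounds the class of a finite group with such an
automorphism, these groups being nilpotent by Thompson's theorem \cite{Tho59}. In particular,
it controls the class of the kernels of finite Frobenius groups.

Higman gave examples showing that
\begin{equation}\label{eq:Higman}
h(p)\geq \frac{p^2-1}{4}
\end{equation}
for odd $p$, and the assertion that equality always holds is known as \emph{Higman's
conjecture}. It is true for the first three odd primes: $h(3)=2$ is classical, $h(5)=6$ is
proved in \cite{Hig57}, and $h(7)=12$ is due to Scimemi and to Hughes \cite{Hug85}. The reader
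may consult \cite{Khu93,Khu98} for accounts of the subject.

The general upper bounds are much larger. Kreknin \cite{Kre63} showed that a Lie ring with a
fixed-point-free automorphism of any finite order $n$ is solvable, and that the largest
possible derived length $k(n)$ is at most $2^n-2$. For an odd prime $n=p$ and derived length
$d$, Kreknin and Kostrikin \cite{KK63} bounded the class by
\begin{equation}\label{eq:KK}
1+(p-1)+\cdots+(p-1)^{d-1}.
\end{equation}
Together, these give a doubly exponential bound for $h(p)$. We know of no earlier improvement
of \eqref{eq:Higman}, and of no earlier lower bound for $k(n)$ growing faster than
logarithmically.

\smallskip

In a different direction, Kannan \cite{Kan24} constructed exceptional Lie superalgebras from
ordinary Lie algebras by \emph{semisimplification}. Elduque, Etingof and Kannan \cite{EEK}
applied this method to the Albert algebra, obtained Kac's Jordan superalgebra in characteristic
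$5$, and deduced that the latter inherits the Cayley-Hamilton equation. Their starting point is
that an algebra of characteristic $\ell$ with an automorphism of order $\ell$ is an algebra in
the tensor category $\Repl$. Modulo negligible morphisms, its Jordan blocks of length $\ell$
vanish, while its multilinear identities survive.

This idea will be used here to show that certain identities \emph{do not} hold. Having no fixed
points amounts to a family of multilinear identities for a graded Lie algebra, so it suffices
to satisfy them modulo negligible morphisms. Thus we may allow an automorphism of order $p$ to
have fixed points, provided that a second automorphism, of order $\ell$, acts on them with
Jordan blocks of length $\ell$ only.

\smallskip

Section \ref{se:Repl} makes this principle precise. Section \ref{se:Triangular} introduces the
Lie algebras to which it will be applied. They consist of triangular derivations of a
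polynomial algebra, and their long commutators imitate a countdown in a positional number
system. A suitable grading is chosen in Section \ref{se:Grading}, and Section \ref{se:Groups}
passes from graded Lie rings to groups with fixed-point-free automorphisms.

The main result, Theorem \ref{th:main}, is obtained in Section \ref{se:Higman}. It gives
\[
h(p)\geq\frac{(p-1)(p-3)}{2}>\frac{p^2-1}{4}\qquad\text{for every prime $p\geq 11$,}
\]
so that \emph{Higman's conjecture holds for $p=3,5,7$ only}, and it gives
$h(p)>4^{\sqrt p}$ for all large $p$. It also turns out that $k(n)\geq\lfloor\sqrt{2n}\rfloor$
for $n\geq 3$, and that \eqref{eq:KK} has the correct order of magnitude for each fixed $d$
(Corollary \ref{co:derived}). All these lower bounds are realized by finite groups as well as
by Lie rings.

Finally, Section \ref{se:Eleven} describes a Lie superalgebra which allows the counterexample
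for $p=11$ to be checked by hand, independently of the rest of the paper.

\smallskip

In what follows, \emph{$p$ is an odd prime, $n\geq 3$ is an integer, and $\FF$ is an
algebraically closed field whose characteristic is an auxiliary prime $\ell$}. We write
$\NN=\{0,1,2,\ldots\}$. Long commutators are left-normed, and the derived series starts with
$\cL^{(0)}=\cL$.

\bigskip

\section{From Lie algebras in \texorpdfstring{$\Repl$}{RepCl} to graded Lie rings}
\label{se:Repl}

\subsection{Semisimplification of \texorpdfstring{$\Repl$}{RepCl}}

Let $\Repl$ be the category of finite-dimensional modules over $\FF$ for the cyclic group $\Cl$
of order $\ell$. Its indecomposable objects are the Jordan blocks $L_1,\ldots,L_\ell$, with
$\dim L_i=i$, and the free modules are the direct sums of copies of $L_\ell$. Free modules are
injective, their direct summands are free, and the tensor product of a free module with any
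module is free.

A morphism $f:X\rightarrow Y$ is \emph{negligible} when $\trace(fg)=0$ for every morphism
$g:Y\rightarrow X$. Linear combinations of negligible morphisms are negligible. The quotient of
$\Repl$ by these morphisms is its semisimplification, the Verlinde category $\Ver_\ell$ (see
\cite{EtOs22} and \cite[\S 2.1]{EEK}). Only the following two properties will be needed.

\begin{lemma}\label{le:negligible}
Let $f:X\rightarrow Y$ be a morphism in $\Repl$.
\begin{enumerate}
\item If $f$ factors through a free module, then it is negligible.
\item If $f$ is a split epimorphism onto a direct summand $Z$ of $Y$, and $\ell$ does not
divide $\dim Z$, then $f$ is not negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
An endomorphism of $L_\ell$ is a scalar plus a nilpotent map, so its trace is $0$. Hence all
endomorphisms of free modules have trace $0$. In (1), $\trace(fg)$ equals the trace of such an
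endomorphism. In (2), let $g$ be a projection $Y\rightarrow Z$ followed by a section of $f$.
Then $\trace(fg)=\dim Z\neq 0$ in $\FF$.
\end{proof}

\subsection{Symmetric powers of Jordan blocks}

Denote by $S^aX$ the $a$th symmetric power of $X$. The elements of the dual $X^*$ act on the
symmetric algebra of $X$ as derivations with constant coefficients. The first assertion below
goes back to Almkvist and Fossum \cite{AF78}.

\begin{lemma}\label{le:symmetric}
Let $X=L_{\ell-e}$, with $0\leq e<\ell$.
\begin{enumerate}
\item For $e<a<\ell$, the module $S^aX$ is free.
\item For $1\leq a\leq e$, the morphism $X^*\otimes S^aX\rightarrow S^{a-1}X$,
$\partial\otimes g\mapsto\partial(g)$, is a split epimorphism in $\Repl$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we use induction on $e$. If $e=0$, the group permutes a basis of $X$ cyclically. It
fixes no monomial of degree $a$ in this basis, because $\ell\nmid a$, so $S^aX$ is free. If
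$e\geq 1$, write $X=X'/\FF v$, where $X'=L_{\ell-e+1}$ and $v$ is a nonzero fixed vector.
Multiplication by $v$ gives an exact sequence
\[
0\longrightarrow S^{a-1}X'\longrightarrow S^aX'\longrightarrow S^aX\longrightarrow 0.
\]
The first two terms are free by induction. Hence the sequence splits and $S^aX$ is free.

For (2), let $\{v_i\}$ and $\{\partial_i\}$ be dual bases of $X$ and $X^*$. The tensor
$\sum_i\partial_i\otimes v_i$ is invariant, so $g\mapsto\sum_i\partial_i\otimes v_ig$ is a
morphism $S^{a-1}X\rightarrow X^*\otimes S^aX$. Euler's identity gives
\[
\sum_i\partial_i(v_ig)=(\dim X+a-1)g=(a-1-e)g,
\]
and this scalar is nonzero in $\FF$ since $-\ell<a-1-e<0$.
\end{proof}

\subsection{Recipe to get graded Lie rings with trivial zero component}

The degree of a homogeneous element in a $\ZZ/n$-graded Lie ring will be called its
\emph{weight}.

\begin{recipe}\label{recipe}
Given $r\geq 1$ and $d_1,\ldots,d_N\in\ZZ/n$, let $\cF$ be the free Lie ring on
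$x_1,\ldots,x_N$, graded by assigning the weight $d_i$ to $x_i$. Let $\cI$ be the ideal
generated by
\begin{itemize}
\item the Lie monomials of weight $0$,
\item the Lie monomials in $\cF^{(r)}$ (these span $\cF^{(r)}$),
\item the Lie monomials in which some generator is repeated.
\end{itemize}
Define $\cQ$ as the quotient of $\cF/\cI$ by its torsion subgroup.
\end{recipe}

The Lie ring $\cQ$ is additively free of finite rank. It is $\ZZ/n$-graded with $\cQ_0=0$, its
class is at most $N$, and its derived length is at most $r$. The problem is to decide which
elements survive in it.

A Lie algebra in $\Repl$ will mean an ordinary finite-dimensional Lie algebra $\cT$ on which
$\Cl$ acts by automorphisms. Given submodules $Y_1,\ldots,Y_N$ of $\cT$, any $f\in\cF$ which is
multilinear in $x_1,\ldots,x_N$ defines, by evaluation, a morphism
\[
f_Y:Y_1\otimes\cdots\otimes Y_N\longrightarrow\cT.
\]

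\begin{theorem}\label{th:transfer}
Let $f\in\cF$ be multilinear. Assume that, for infinitely many primes $\ell$, there are a Lie
algebra $\cT$ in $\Repl$, a grading $\cT=\bigoplus_{d\in\ZZ/n}\cT_d$ by submodules, and
submodules $Y_i\subseteq\cT_{d_i}$, such that
\[
\cT_0\ \text{is free},\qquad \cT^{(r)}=0,\qquad f_Y\ \text{is not negligible}.
\]
Then the image of $f$ in the Lie ring $\cQ$ of Recipe \ref{recipe} is nonzero.
\end{theorem}

\begin{proof}
Otherwise $mf\in\cI$ for some integer $m\geq 1$. Choose one of the given primes $\ell$ not
dividing $m$.

The ideal $\cI$ is spanned by the monomials $g=[u,x_{i_1},\ldots,x_{i_k}]$, $k\geq 0$, where
$u$ is one of the monomials listed in Recipe \ref{recipe}. Taking multilinear components, $mf$
is an integral combination of those $g$ which are multilinear in $x_1,\ldots,x_N$. For such a
$g$, either $u\in\cF^{(r)}$ or $u$ has weight $0$.

In the first case $g_Y=0$. In the second case $g_Y$ factors through the free module
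$\cT_0\otimes Y_{i_1}\otimes\cdots\otimes Y_{i_k}$, so it is negligible by Lemma
\ref{le:negligible}. Therefore $mf_Y$ is negligible. As $m\neq 0$ in $\FF$, so is $f_Y$, a
contradiction.
\end{proof}

\begin{remark}
The hypotheses say that the semisimplification of $\cT$ is a graded Lie algebra in $\Ver_\ell$
with trivial zero component, in which the graded identity $f=0$ fails. The component $\cT_0$
itself may be large.
\end{remark}

\bigskip

\section{Triangular derivations}\label{se:Triangular}

Fix $r\geq 2$ and positive integers $e_1,\ldots,e_{r-1}$. Put $e_r=1$ and
\begin{equation}\label{eq:c}
b_j\bydef\prod_{i<j}(e_i+1)\quad(1\leq j\leq r),\qquad c\bydef b_r.
\end{equation}
For $a=(a_1,\ldots,a_{j-1})\in\NN^{j-1}$, write $\val{a}=\sum_ia_ib_i$, and call $a$
\emph{reduced} if $a_i\leq e_i$ for all $i$. Expansion in mixed radix shows that
$a\mapsto\val{a}$ is a bijection from the reduced tuples in $\NN^{j-1}$ onto
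$\{0,1,\ldots,b_j-1\}$. Tuples of different lengths will be added after padding with zeros on
the right, and $\epsilon_i$ will denote the $i$th unit tuple.

Let $\ell>c$ be a prime, let $X_j=L_{\ell-e_j}$, and consider the polynomial algebra
$S(X_1\oplus\cdots\oplus X_r)$. For $1\leq j\leq r$ and $a\in\NN^{j-1}$, the module
\[
T(a,j)\bydef S^{a_1}X_1\otimes\cdots\otimes S^{a_{j-1}}X_{j-1}\otimes X_j^*
\]
is a space of derivations of this algebra. It is spanned by the derivations $g\partial$, where
$\partial\in X_j^*$ and $g$ has multidegree $a$.

Let $g\partial\in T(a,j)$ and $g'\partial'\in T(a',i)$, with $i\leq j$. Since $\partial(g')=0$,
we have
\begin{equation}\label{eq:bracket}
[g\partial,g'\partial']=-g'\partial'(g)\,\partial.
\end{equation}
This is $0$ if $i=j$ or if $a_i=0$, and otherwise it lies in $T(a+a'-\epsilon_i,j)$. In the
latter case, $\val{a'}<b_i$ implies $\val{a+a'-\epsilon_i}<\val{a}$. Hence
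\begin{equation}\label{eq:T}
\cT\bydef\bigoplus_{j=1}^r\ \bigoplus_{\substack{a\in\NN^{j-1}\\ \val{a}<b_j}}T(a,j)
\end{equation}
is a Lie algebra in $\Repl$. By induction on $k$, only summands with $j>k$ contribute to
$\cT^{(k)}$. In particular, $\cT^{(r)}=0$.

\begin{lemma}\label{le:summands}
\begin{enumerate}
\item If $T(a,j)$ is a summand in \eqref{eq:T} and $a$ is not reduced, then $T(a,j)$ is free.
\item Let $a\in\NN^{j-1}$ be reduced and nonzero, let $i$ be the first index with $a_i\neq 0$,
and let $a'\in\NN^{i-1}$ be reduced. Then $a+a'-\epsilon_i$ is reduced, and the bracket
\[
T(a,j)\otimes T(a',i)\longrightarrow T(a+a'-\epsilon_i,j)
\]
is a split epimorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), some $i$ satisfies $e_i<a_i\leq\val{a}<c<\ell$. The tensor factor $S^{a_i}X_i$ is then
free by Lemma \ref{le:symmetric}(1).

In (2) we have
\[
a+a'-\epsilon_i=(a'_1,\ldots,a'_{i-1},a_i-1,a_{i+1},\ldots,a_{j-1}),
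\]
which is reduced. In \eqref{eq:bracket}, the polynomial $g'$ involves only
$X_1,\ldots,X_{i-1}$, while $g$ involves only $X_i,\ldots,X_{j-1}$. Thus, up to a sign and the
order of the factors, the bracket is the tensor product of an identity map with
$X_i^*\otimes S^{a_i}X_i\rightarrow S^{a_i-1}X_i$. Lemma \ref{le:symmetric}(2) applies.
\end{proof}

Consider the multilinear monomials $\gamma_c=[x_1,\ldots,x_c]$ and $\delta_k$, where
$\delta_0=x_1$ and $\delta_{k+1}$ is the bracket of two copies of $\delta_k$ in disjoint sets
of variables. Thus $\delta_k$ has $2^k$ variables, and its values span the $k$th derived ideal.

\begin{proposition}\label{pr:countdown}
Let $f$ be $\gamma_c$ or $\delta_{r-1}$. There are summands $Y_1,Y_2,\ldots$ in \eqref{eq:T},
one for each variable of $f$ and with labels $(a,j)$ independent of $\ell$, such that $f_Y$ is
not negligible.
\end{proposition}

\begin{proof}
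The summand $T(0,r)=X_r^*$ has dimension $\ell-1$. By Lemma \ref{le:negligible}(2), it is
enough to make $f_Y$ a split epimorphism onto it. Note that compositions and tensor products of
split epimorphisms are split epimorphisms.

Suppose $f=\gamma_c$, and write $E_i=T\bigl((e_1,\ldots,e_{i-1}),i\bigr)$. Let $a\in\NN^{r-1}$
be reduced, with first nonzero entry $a_i$. By Lemma \ref{le:summands}(2), the bracket is a
split epimorphism $T(a,r)\otimes E_i\rightarrow T(a^-,r)$, where
\[
a^-=(e_1,\ldots,e_{i-1},a_i-1,a_{i+1},\ldots,a_{r-1}).
\]
The tuple $a^-$ is reduced, and $\val{a^-}=\val{a}+(b_i-1)-b_i=\val{a}-1$. Start with
$Y_1=E_r$, whose tuple has value $c-1$, and repeat this step, taking each time the appropriate
$E_i$ as the next argument. After exactly $c-1$ steps we reach $T(0,r)$, as required.

Suppose now $f=\delta_{r-1}$. For $0\leq k<j\leq r$, let $U_{k,j}=T(a,j)$, where
$a_1=\cdots=a_k=0$ and $a_{k+1}=\cdots=a_{j-1}=1$. For $j>k+1$, Lemma \ref{le:summands}(2),
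with $i=k+1$ and $a'=0$, shows that the bracket
\[
U_{k,j}\otimes U_{k,k+1}\longrightarrow U_{k+1,j}
\]
is a split epimorphism. By induction on $k$, for each $j>k$ the monomial $\delta_k$, evaluated
on suitable modules $U_{0,i}$, is a split epimorphism onto $U_{k,j}$. Finally,
$U_{r-1,r}=T(0,r)$.
\end{proof}

\begin{remark}
The countdown in this proof is familiar from Kaloujnine's description of the central series of
the Sylow subgroups of symmetric groups \cite{Kal48}.
\end{remark}

\bigskip

\section{A suitable grading by \texorpdfstring{$\ZZ/n$}{Z/n}}\label{se:Grading}

Let $s\geq 0$, and let $m_0,m_1,\ldots,m_s$ be positive integers with
\begin{equation}\label{eq:budget}
m_0+\sum_{i=1}^s i\,m_i\leq n-2.
\end{equation}
Apply the construction in Section \ref{se:Triangular} with $r=s+2$, and give the elements of
$X_j$ the weight $w_j$, where
\begin{equation}\label{eq:weights}
\begin{split}
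(e_1,\ldots,e_{r-1})&=(m_s,m_{s-1},\ldots,m_1,m_0),\\
(w_1,\ldots,w_r)&=(s,s-1,\ldots,1,-1,-m_0-1).
\end{split}
\end{equation}
This grades the polynomial algebra by $\ZZ/n$, and hence it grades $\cT$ by submodules. The
weight of $T(a,j)$ is the class modulo $n$ of the integer
\[
w(a,j)\bydef\sum_{i<j}a_iw_i-w_j.
\]

\begin{lemma}\label{le:zero}
The component $\cT_0$ is a free module.
\end{lemma}

\begin{proof}
By Lemma \ref{le:summands}(1), it suffices to show that $0<\lvert w(a,j)\rvert<n$ whenever $a$
is reduced. Write $M=\sum_{i=1}^si\,m_i$, so that $s\leq M$ and $M+m_0+1\leq n-1$.
\begin{itemize}
\item If $j\leq s$ and $a=0$, then $w(a,j)=-w_j$, with $1\leq w_j\leq s$.
\item If $j\leq s$ and $a\neq 0$, then $1\leq w(a,j)\leq M$, because $w_i>w_j>0$ for all $i<j$.
\item If $j=s+1$, then $1\leq w(a,j)\leq M+1$.
\item If $j=s+2$, then $-m_0\leq\sum_ia_iw_i\leq M$, so $1\leq w(a,j)\leq M+m_0+1$.
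\end{itemize}
The result follows.
\end{proof}

\begin{theorem}\label{th:graded}
If \eqref{eq:budget} holds, there is a $\ZZ/n$-graded Lie ring $\cQ$, additively free of finite
rank and with $\cQ_0=0$, which has derived length $s+2$ and is nilpotent of class
\[
c=(m_0+1)(m_1+1)\cdots(m_s+1).
\]
\end{theorem}

\begin{proof}
This $c$ is the number in \eqref{eq:c}. For $f=\gamma_c$ and for $f=\delta_{r-1}$, take the
modules $Y_i$ of Proposition \ref{pr:countdown}. Their weights $d_i$ do not depend on $\ell$.
Let $\cQ'$ and $\cQ''$ be the respective Lie rings given by Recipe \ref{recipe}.

By Lemma \ref{le:zero}, the hypotheses of Theorem \ref{th:transfer} hold for all primes
$\ell>c$. Thus $\gamma_c\neq 0$ in $\cQ'$, and $\delta_{r-1}\neq 0$ in $\cQ''$. It follows that
$\cQ'$ has class $c$ and derived length at most $r$, while $\cQ''$ has derived length $r$ and
class $2^{r-1}\leq c$. Take $\cQ=\cQ'\oplus\cQ''$.
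\end{proof}

\bigskip

\section{From graded Lie rings to groups}\label{se:Groups}

The auxiliary prime $\ell$ has now disappeared. It remains to turn the grading into an
automorphism and to exponentiate, which is done by standard arguments.

\begin{theorem}\label{th:groups}
Assume \eqref{eq:budget}, and let $c=\prod_{i=0}^s(m_i+1)$. There exist
\begin{enumerate}
\item a Lie ring, additively free of finite rank,
\item a torsion-free nilpotent group,
\item a finite $q$-group, for each prime $q$ not dividing $n$,
\end{enumerate}
each of which has class $c$, derived length $s+2$, and a fixed-point-free automorphism of order
$n$.
\end{theorem}

\begin{proof}
Add to the Lie ring $\cQ$ of Theorem \ref{th:graded} a central direct summand $\ZZ$ of weight
$1$. Let $\omega\in\CC$ be a primitive $n$th root of unity, and put
$\cL=(\cQ\oplus\ZZ)\otimes_\ZZ\ZZ[\omega]$. Multiplication by $\omega^d$ on the component of
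weight $d$ defines an automorphism $\varphi$ of $\cL$ of order $n$. Since the weight $0$ does
not occur,
\begin{equation}\label{eq:norm}
1+\varphi+\cdots+\varphi^{n-1}=0.
\end{equation}
A fixed point is thus annihilated by $n$, so it is $0$. This proves (1).

The Baker-Campbell-Hausdorff formula $xy=x+y+\sum_{k=2}^cH_k(x,y)$ makes $\cL\otimes_\ZZ\QQ$ a
torsion-free group with the same class and derived length as this Lie algebra (see
\cite[Chapters 9 and 10]{Khu98}). Here $H_k$ is a rational combination of Lie monomials of
degree $k$. Let $m$ be a common denominator of all their coefficients. Then
\[
x*y\bydef x+y+\sum_{k=2}^cm^{k-1}H_k(x,y)
\]
defines a group $G=(\cL,*)$, which embeds in the previous one by $x\mapsto mx$. The map
$\varphi$ is a fixed-point-free automorphism of $G$.

A group commutator in $N$ distinct arguments is the corresponding Lie monomial plus terms of
degree greater than $N$. Such terms vanish on the $N$ generators of a Lie ring given by Recipe
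\ref{recipe}. Hence the group commutators of shapes $\gamma_c$ and $\delta_{s+1}$, evaluated in
$G$ on the generators of $\cQ'$ and $\cQ''$ respectively, are nonzero multiples of the
corresponding Lie monomials. Therefore $G$ has class $c$ and derived length $s+2$, which proves
(2).

As $x*y$ is an integral combination of Lie monomials, the operation $*$ descends to
$\cL/q^t\cL$ for any $t\geq 1$. This gives a finite $q$-group, which is a quotient of $G$. For
large $t$ the two commutators above survive in it, and $\varphi$ still has order $n$ on it. By
\eqref{eq:norm}, a fixed point is annihilated by both $n$ and $q^t$, so it is trivial. This
proves (3).
\end{proof}

\bigskip

\section{From Higman's bound to superpolynomial growth}\label{se:Higman}

We must now choose the integers $m_i$. Write $\lambda_k=\log(1+\frac1k)$, with natural
logarithms, and
\[
\kappa\bydef\sum_{k\geq 1}\lambda_k^2\approx 0.977.
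\]
The inequality $\lambda_k>(k+\frac12)^{-1}$ gives
$\sum_{k\geq 2}\lambda_k^2>\frac{\pi^2}{2}-4-\frac49>0.49>(\log 2)^2$. Hence
$\kappa>2(\log 2)^2$, that is,
\begin{equation}\label{eq:kappa}
\sqrt{2\kappa}>\log 4.
\end{equation}

\begin{lemma}\label{le:optimize}
For all large $n$ there are positive integers $m_0,\ldots,m_s$ satisfying \eqref{eq:budget},
with $\sum_{i=0}^s\log(m_i+1)\geq\sqrt{2\kappa n}-O(\log n)$.
\end{lemma}

\begin{proof}
Let $t=\sqrt{2n/\kappa}-\log n$ and $J_k=\lfloor t\lambda_k\rfloor$. The sequence $J_k$ is
nonincreasing, and it vanishes for $k\geq t$ because $\lambda_k<1/k$. Put $s=J_1$ and $m_0=1$.
For $1\leq i\leq s$, let $m_i$ be the number of indices $k$ with $J_k\geq i$. Thus $k\leq m_i$
if and only if $i\leq J_k$. Using $\lambda_1+\cdots+\lambda_m=\log(m+1)$, we get
\[
\begin{split}
\sum_{i=1}^si\,m_i&=\sum_k\frac{J_k(J_k+1)}{2}\leq\frac{\kappa t^2+t\log(t+1)}{2}\\
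&=n-\Bigl(1-\frac{1}{4\kappa}+o(1)\Bigr)\sqrt{2\kappa n}\,\log n.
\end{split}
\]
As $4\kappa>1$, this is at most $n-3$ for large $n$, and \eqref{eq:budget} holds. Moreover,
$t\sum_{k>t}\lambda_k^2\leq t/\lfloor t\rfloor\leq 2$, so
\[
\sum_{i=1}^s\log(m_i+1)=\sum_kJ_k\lambda_k\geq\sum_{k\leq t}(t\lambda_k-1)\lambda_k
\geq\kappa t-2-\log(t+1),
\]
which is $\sqrt{2\kappa n}-O(\log n)$.
\end{proof}

\begin{theorem}\label{th:main}
Higman's conjecture is false for every prime $p\geq 11$. More precisely:
\begin{enumerate}
\item $h(p)\geq\frac12(p-1)(p-3)>\frac14(p^2-1)$ for every prime $p\geq 11$.
\item $h(p)\geq\exp\bigl(\sqrt{2\kappa p}-O(\log p)\bigr)$. In particular,
$h(p)>4^{\sqrt p}$ for all large $p$, and $h(p)$ is not bounded by any polynomial in $p$.
\end{enumerate}
These lower bounds are realized by Lie rings, by torsion-free nilpotent groups, and by finite
$q$-groups for every prime $q\neq p$.
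\end{theorem}

\begin{proof}
For (1), apply Theorem \ref{th:groups} with $n=p$, $s=2$, and
\[
m_0=\frac{p-3}{2},\qquad m_1=\frac{p-5}{2},\qquad m_2=1.
\]
Then $m_0+m_1+2m_2=p-2$ and $c=\frac12(p-1)(p-3)$, which exceeds $\frac14(p^2-1)$ by
$\frac14(p-1)(p-7)$. Part (2) follows from Theorem \ref{th:groups}, Lemma \ref{le:optimize},
and \eqref{eq:kappa}.
\end{proof}

\begin{remark}\label{re:small}
For $p\geq 5$, the choice $s=1$, $m_0=\frac{p-1}{2}$, $m_1=\frac{p-3}{2}$ recovers exactly
Higman's bound \eqref{eq:Higman}. For $p=7$, the choice in the proof above gives class $12$,
the known value of $h(7)$. For the next primes, Theorem \ref{th:groups} gives the following:
\[
\begin{array}{c|l|c|c}
p&(m_0,\ldots,m_s)&(p^2-1)/4&\text{class obtained}\\ \hline
11&(4,3,1)&30&40\\
13&(3,3,1,1)&42&64\\
17&(4,4,2,1)&72&150\\
19&(5,5,2,1)&90&216\\
23&(5,5,2,1,1)&132&432
\end{array}
\]
\end{remark}

The derived length of our examples is known too, and this has two further consequences.

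\begin{corollary}\label{co:derived}
\begin{enumerate}
\item $k(n)\geq\lfloor\sqrt{2n}\rfloor$ for every $n\geq 3$.
\item Let $d\geq 2$ and $p\geq(d-1)^2+2$. There is a Lie ring of derived length $d$, with a
fixed-point-free automorphism of order $p$, whose class exceeds
\[
\frac{(p-2)^{d-1}}{(d-1)^{d-1}\,(d-2)!}.
\]
Hence, for fixed $d$, the bound \eqref{eq:KK} is sharp up to a factor depending only on $d$.
\end{enumerate}
Both lower bounds are also realized by finite nilpotent groups.
\end{corollary}

\begin{proof}
For (1), let $r=\lfloor\sqrt{2n}\rfloor\geq 2$, and take $s=r-2$ and all $m_i=1$. Condition
\eqref{eq:budget} reads $r^2-3r+8\leq 2n$. For $r=2$ this says $n\geq 3$, and for $r\geq 3$ it
follows from $r^2\leq 2n$.

For (2), let $u=(p-2)/(d-1)\geq d-1$. Take $s=d-2$, $m_0=\lfloor u\rfloor$, and
$m_i=\lfloor u/i\rfloor$ for $1\leq i\leq s$. These integers are positive, they satisfy
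\eqref{eq:budget}, and $\prod_{i=0}^s(m_i+1)>u^{d-1}/(d-2)!$. In both cases Theorem
\ref{th:groups} applies.
\end{proof}

\begin{remark}
Theorem \ref{th:main} does not determine the growth of $h(p)$. A wide gap remains between it
and the doubly exponential upper bound recalled in the Introduction.
\end{remark}

\bigskip

\section{From Jordan blocks to odd variables: the case \texorpdfstring{$p=11$}{p=11}}
\label{se:Eleven}

The module $L_{\ell-e}$ was chosen because its symmetric powers vanish in $\Ver_\ell$ beyond
degree $e$. A sum of $e$ copies of $L_{\ell-1}$ has the same property, and it semisimplifies to
a purely odd vector superspace of dimension $e$ (see \cite[\S 2.2]{EEK}). This suggests
replacing each $X_j$ by $e_j$ Grassmann variables, and returning to ordinary Lie algebras
through the Grassmann envelope. The use of superalgebras to disprove identities in this way is
a well-known technique (see \cite{She91}). We carry it out for $p=11$, which gives a second
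proof that $h(11)\geq 40$.

Consider the Grassmann algebra over $\CC$ on the odd variables
\[
\alpha,\qquad\beta_1,\beta_2,\beta_3,\qquad\eta_1,\eta_2,\eta_3,\eta_4,\qquad\theta,
\]
with weights $2$, $1$, $-1$, and $-5$ respectively, as in \eqref{eq:weights}. Let $\cW$ be the
Lie superalgebra of its triangular superderivations. It has dimension $327$, and it is the
direct sum of the following subspaces:
\[
\begin{array}{l|c|l}
\text{spanned by}&\text{dimension}&\text{weights}\\ \hline
\partial_\alpha&1&-2\\
g(\alpha)\,\partial_{\beta_i}&6&-1,\ 1\\
g(\alpha,\beta)\,\partial_{\eta_i}&64&1,\ldots,6\\
g(\alpha,\beta,\eta)\,\partial_\theta&256&1,\ldots,10
\end{array}
\]
None of these weights is divisible by $11$.

Start with $g\partial_\theta$, where $g=\alpha\beta_1\beta_2\beta_3\eta_1\eta_2\eta_3\eta_4$,
and take successive brackets with
\begin{itemize}
\item $\partial_\alpha$, if $\alpha$ occurs in $g$;
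\item $\alpha\partial_{\beta_i}$, if $\alpha$ does not occur but $\beta_i$ does;
\item $\alpha\beta_1\beta_2\beta_3\partial_{\eta_i}$, if $g$ is a product of $\eta$'s that
includes $\eta_i$.
\end{itemize}
Each step replaces $g$, up to sign, by another nonzero monomial, and it lowers
$\deg_\alpha g+2\deg_\beta g+8\deg_\eta g$ by exactly $1$. This number starts at $39$. Thus a
commutator of $40$ elements of $\cW$, each homogeneous for the parity, equals
$\pm\partial_\theta$.

Let $\Gamma$ be the Grassmann algebra on $40$ further generators. The envelope
\[
(\Gamma\subo\otimes\cW\subo)\oplus(\Gamma\subuno\otimes\cW\subuno)
\]
is an ordinary finite-dimensional complex Lie algebra, with weights inherited from $\cW$.
Tensor the odd entries of the commutator above with distinct generators of $\Gamma$, and the
even ones with $1$. This gives a nonzero commutator of length $40$ in the envelope.
Multiplication by $e^{2\pi id/11}$ in weight $d$ is a fixed-point-free automorphism of order
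$11$. Hence $h(11)\geq 40$, whereas Higman's conjecture predicts $30$.

\bigskip

\begin{thebibliography}{EtOs22}

\bibitem[AF78]{AF78}
G.~Almkvist and R.~Fossum, \emph{Decomposition of exterior and symmetric powers of
indecomposable $\ZZ/p\ZZ$-modules in characteristic $p$ and relations to invariants}, Lecture
Notes in Math. \textbf{641}, Springer, Berlin, 1978, 1--111.

\bibitem[EEK]{EEK}
A.~Elduque, P.~Etingof, and A.S.~Kannan, \emph{From the Albert algebra to Kac's
ten-dimensional Jordan superalgebra via tensor categories in characteristic $5$}, arXiv
preprint, April 2024.

\bibitem[EtOs22]{EtOs22}
P.~Etingof and V.~Ostrik, \emph{On semisimplification of tensor categories}, in:
Representation Theory and Algebraic Geometry, Trends Math., Birkh\"auser, Cham, 2022, 3--35.

\bibitem[Hig57]{Hig57}
G.~Higman, \emph{Groups and rings having automorphisms without non-trivial fixed elements},
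J.~London Math. Soc. \textbf{32} (1957), 321--334.

\bibitem[Hug85]{Hug85}
I.~Hughes, \emph{Groups with fixed-point-free automorphisms}, C.~R. Math. Rep. Acad. Sci.
Canada \textbf{7} (1985), 61--66.

\bibitem[Kal48]{Kal48}
L.~Kaloujnine, \emph{La structure des $p$-groupes de Sylow des groupes sym\'etriques finis},
Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{65} (1948), 239--276.

\bibitem[Kan24]{Kan24}
A.S.~Kannan, \emph{New constructions of exceptional simple Lie superalgebras with integer
Cartan matrix in characteristics $3$ and $5$ via tensor categories}, Transform. Groups
\textbf{29} (2024).

\bibitem[Khu93]{Khu93}
E.I.~Khukhro, \emph{Nilpotent groups and their automorphisms}, Walter de Gruyter, Berlin, 1993.

\bibitem[Khu98]{Khu98}
E.I.~Khukhro, \emph{$p$-Automorphisms of finite $p$-groups}, London Math. Soc. Lecture Note
Ser. \textbf{246}, Cambridge University Press, 1998.

\bibitem[Kre63]{Kre63}
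V.A.~Kreknin, \emph{Solvability of Lie algebras with a regular automorphism of finite period},
Dokl. Akad. Nauk SSSR \textbf{150} (1963), 467--469.

\bibitem[KK63]{KK63}
V.A.~Kreknin and A.I.~Kostrikin, \emph{Lie algebras with regular automorphisms}, Dokl. Akad.
Nauk SSSR \textbf{149} (1963), 249--251.

\bibitem[She91]{She91}
I.P.~Shestakov, \emph{Superalgebras and counterexamples}, Siberian Math. J. \textbf{32} (1991),
1052--1060.

\bibitem[Tho59]{Tho59}
J.G.~Thompson, \emph{Finite groups with fixed-point-free automorphisms of prime order}, Proc.
Nat. Acad. Sci. U.S.A. \textbf{45} (1959), 578--581.

\end{thebibliography}

\end{document}
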